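\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ques}[thm]{Question}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Homeo}{\mathrm{Homeo}}
\newcommand{\Top}{\mathrm{Top}}
\newcommand{\Sm}{\mathrm{Sm}}
\newcommand{\Smf}{\mathrm{Sm}^{f}}
\newcommand{\del}{\partial}
\newcommand{\id}{\mathrm{id}}
\newcommand{\cF}{\mathcal{F}}

\title[Smoothing theory fails for the 4-disk]{Formally trivial diffeomorphisms and the failure of smoothing theory for the 4-disk}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
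For $n\neq 4$, Morlet's theorem identifies $B\Diff_\del(D^n)$ with a component of $\Omega^n(\Top(n)/O(n))$. We prove that this fails for $n=4$. We construct a diffeomorphism of the 4-disk that is formally trivial but not smoothly isotopic to the identity. We also show that Morlet's map fails to be an isomorphism on homotopy groups in infinitely many degrees.
\end{abstract}

\maketitle

\section{Introduction}

Outside dimension four, the difference between the smooth and topological categories is accounted for by tangent bundles. This is the content of smoothing theory. Gauge theory has long shown that the principle breaks down for 4-manifolds with enough homology. This paper is about the 4-disk.

One way to arrive at this case is through exotic codimension-1 submanifolds. Konno, Mukherjee and Taniguchi \cite{KMT} constructed these in small closed 4-manifolds. They were motivated by the Schoenflies and Smale conjectures, and asked what happens in $S^4$. The basic case is that of embeddings $D^3\to D^4$ that are standard on the boundary. The space of locally flat embeddings is contractible by the Alexander trick. The space of smooth embeddings is connected if and only if the Schoenflies conjecture holds, and its standard component is homotopy equivalent to $B\Diff_\del(D^4)$ (see \cite{BG}). So every non-zero homotopy class of $B\Diff_\del(D^4)$ is an exotic family of codimension-1 submanifolds.

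Such classes exist, by work of Watanabe \cite{Wat} in higher degrees and of Kang, Park and Taniguchi \cite{KPT} in degree one. It has remained open whether they are all explained by tangent bundles, as in every other dimension. The following definition makes the question precise.

\begin{defn}
Let $X$ be a compact smooth 4-manifold. A \emph{formal smooth structure} on $X$ is a fibrewise smooth structure on its topological tangent microbundle that agrees near $\del X$ with the given one. These form a space $\Smf(X)$, which is equivalent to the space of lifts of the tangent microbundle along $BO(4)\to B\Top(4)$ relative to $\del X$ \cite[Essays IV and V]{KS}. The group $\Homeo_\del(X)$ acts by pullback, and $\Diff_\del(X)$ fixes the point $\tau$ given by the smooth structure.

A topological isotopy $h_u$ from the identity to $f\in\Diff_\del(X)$ therefore gives a loop $h_u^*\tau$ in $\Smf(X)$. We call $f$ \emph{formally trivial} if this loop is null-homotopic for some such isotopy.
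\end{defn}

Write $\Sm(X)=\Homeo_\del(X)/\Diff_\del(X)$. This is the space of smooth structures on $X$ that are diffeomorphic to the given one relative to the boundary. Since $\Homeo_\del(D^4)$ is contractible, $h\mapsto h^*\tau$ defines \emph{Morlet's map}
\[
m\colon B\Diff_\del(D^4)\simeq \Sm(D^4)\longrightarrow \Smf(D^4)\simeq\Omega^4(\Top(4)/O(4)).
\]
Its kernel on $\pi_1$ consists of the formally trivial mapping classes. For $n\neq4$ the analogous map is a weak equivalence onto a component \cite{BL,KS}. Our first theorem shows that it is not for $n=4$.

\begin{thm}\label{thm:A}
There is a formally trivial diffeomorphism $f\in\Diff_\del(D^4)$ that is not smoothly isotopic to the identity. In particular, $m$ is not injective on $\pi_1$. Moreover, $f$ remains smoothly non-trivial when it is extended by the identity to $S^4$ or to $S^1\times S^3$.
\end{thm}

\begin{cor}
Every compact smooth 4-manifold that embeds in $S^1\times S^3$ has a formally trivial diffeomorphism that is not smoothly isotopic to the identity relative to the boundary.
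\end{cor}

The failure is not confined to low degrees.

\begin{thm}\label{thm:B}
The homomorphism $m_*\colon\pi_jB\Diff_\del(D^4)\to\pi_{j+4}(\Top(4)/O(4))$ fails to be an isomorphism for infinitely many $j$.
\end{thm}

\begin{rem}
Lin and Xie \cite{LX} showed that the configuration space integrals which detect Watanabe's classes depend only on the formal smooth structure. So they cannot detect the kernel of $m_*$. Knudsen and Kupers \cite{KK} proved a related statement for embedding calculus.

An exotic diffeomorphism of $S^4$ was announced by Gabai, Gay and Hartman \cite{GGH}, and one was constructed in \cite{KPT}. These results do not give Theorem~\ref{thm:A}, because $\pi_5(\Top(4)/O(4))$ is unknown. We do not decide whether those diffeomorphisms are formally trivial.
\end{rem}

\begin{rem}
Exotic 4-spheres have recently been announced; see \cite{Ver} for an account. Their existence concerns the other components of the space of all smooth structures on $D^4$. Our theorems concern the component of the standard structure, and do not use that announcement.
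\end{rem}

The proof produces the formal trivialization by a conjugation. We start from an $s$-cobordism of Cappell and Shaneson \cite{CS}, whose universal cover is standard by a theorem of Akbulut \cite{Akb}. It gives a free $\Z/4$-action on $S^3\times[0,1]$, and surgery theory shows that this action is formally conjugate to a linear one. Using Miyazawa's work \cite{Miy}, we compute that its real Seiberg--Witten degree is $3$.

We then show that this degree obstructs an isotopy from the generator to the identity. The obstruction is a version of the invariant of Lin and Mukherjee \cite{LM}. The idea of computing that invariant from a real degree is due to \cite{KPT}, where it is done for branched involutions. Theorem~\ref{thm:B} comes from stacking copies of the action.

Our methods say nothing about the Schoenflies conjecture itself, and they see only the prime $2$.

\begin{ques}
Is $m$ a rational homotopy equivalence? Is it surjective on homotopy groups?
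\end{ques}

\section{Proof of main results}

Throughout, $I=[0,1]$, and spaces of structures and of automorphisms are understood simplicially. We use the fact that $\Top(4)/O(4)\to\Top/O$ is 5-connected \cite[Theorem 8.7A]{FQ}. In particular, $\Top(4)/O(4)$ is 2-connected.

\subsection{A formally standard smooth structure}

Let the quaternion group $Q_8$ act on $S^3\subset\mathbb H$ by left multiplication, and put $Q=S^3/Q_8$. There is a Klein bottle $K\subset Q$ whose complement is an open solid torus. We write $\pi_1K=\langle x,y\mid yxy^{-1}=x^{-1}\rangle$, where $x$ and $y$ map to $i$ and $j$ in $Q_8$. Let $\nu K$ be a tubular neighborhood of $K\times\{1/2\}$ in $Q\times I$. Let $T_0$ be a torus with an open disk removed, and let $M\to K$ be the $T_0$-bundle with monodromies
\[
\begin{pmatrix}-1&0\\0&-1\end{pmatrix}\ \text{along }x,
\qquad
\begin{pmatrix}0&1\\1&1\end{pmatrix}\ \text{along }y.
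\]

\begin{thm}[Cappell--Shaneson \cite{CS}, Akbulut \cite{Akb}]\label{thm:CS}
There is an isomorphism of circle bundles $\del M\cong\del\nu K$ for which $(Q\times I\setminus\nu K)\cup M$ is an $s$-cobordism from $Q$ to $Q$ with universal cover diffeomorphic to $S^3\times I$.
\end{thm}

We will not need to know which isomorphism this is. We pass to the double cover $L=S^3/\langle i\rangle$ of $Q$. The preimage of $K$ is a Heegaard torus $T\subset L$. The group $H_1(T)$ has basis $x$ and $z=y^2$, and the meridians of the two solid tori are $z\pm2x$. The corresponding double cover of the $s$-cobordism is an $h$-cobordism
\[
V=(L\times I\setminus T\times D^2)\cup_Y M',\qquad Y=T\times S^1,
\]
where $M'\to T$ is the pullback of $M$. Here $D^2$ is the product of a normal interval to $T$ in $L$ with a subinterval of $I$. The group $H_1(Y)$ has basis $x,z,\lambda$, where $\lambda$ is the class of $S^1=\del T_0$.

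Let $\kappa$ be the $(-2,3,7)$-pretzel knot. Let $X_\kappa$ be the mapping torus of the deck involution of the double branched cover $\Sigma_2(\kappa)$.

\begin{lem}\label{lem:fill}
The manifold $M'$ is the mapping torus of an involution on the exterior $E$ of the figure-eight knot, and $z,\lambda$ span $H_1(\del E)$. Attaching $T^2\times D^2$ to $M'$ so as to kill $z+\lambda$ or $z-\lambda$, for the appropriate sign, gives $X_\kappa$.
\end{lem}

\begin{proof}
The mapping class group of $T_0$ relative to its boundary is the braid group $B_3=\langle s_1,s_2\rangle$. The kernel of $B_3\to SL_2(\Z)$ is generated by the boundary twist $(s_1s_2)^6$, which has exponent sum $12$.

The identification $\del M\cong\del\nu K$ makes the monodromy along $y$ an orientation-reversing mapping class that restricts to a fixed reflection on $\del T_0$. Its square $\beta\in B_3$ is the monodromy along $z$. Conjugation by an orientation-reversing class changes the sign of the exponent sum, so $\beta$ has exponent sum zero. Its image in $SL_2(\Z)$ has trace $3$, and so is conjugate to the image of $s_2^{-1}s_1$. Hence $\beta$ is conjugate to $s_2^{-1}s_1$, and its mapping torus is $E$.

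View $T_0$ as the double cover of a disk branched at three points. The deck involution represents $-\id$ and induces an involution of $E$. A $T_0$-bundle is determined by its monodromy in $GL_2(\Z)$, so $M'$ is the mapping torus of this involution.

Dehn filling $E$ along one of $z\pm\lambda$ gives the open book with monodromy
\[
(s_1s_2)^6s_2^{-1}s_1=(s_1s_2)^5s_1^2 .
\]
This open book is the double cover of $S^3$ branched along the closure of that braid, and our involution extends to its deck involution. The closure is $\kappa$.
\end{proof}

\begin{prop}\label{prop:formal}
There is a smooth structure $\Sigma$ on $L\times I$, standard near the boundary, with the following properties.
\begin{enumerate}
\item $(L\times I)_\Sigma$ is diffeomorphic to $V$ relative to the boundary.
\item The formal smooth structure of $\Sigma$ is joined to the standard one by a path in $\Smf(L\times I)$.
\item The lift $\widetilde\Sigma$ of $\Sigma$ to $S^3\times I$ is diffeomorphic to the standard structure relative to the boundary.
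\end{enumerate}
\end{prop}

\begin{proof}
Collapsing the fibres $T_0$ to disks gives a map $\varphi\colon V\to L\times I$ that is the identity outside $M'$. It is a homotopy equivalence because $V$ is an $h$-cobordism, and it is simple because $\mathrm{Wh}(\Z/4)=0$.

We claim that the normal invariant of $\varphi$ in $[(L\times I)/\del,\,G/O]$ vanishes. The homotopy groups of $G/O$ in degrees $1,\dots,4$ are $0,\Z/2,0,\Z$. The first obstruction lies in $H^2(L\times I,\del;\Z/2)$. It is detected on the annulus $\gamma\times I$, where $\gamma$ is the core of a Heegaard solid torus. It vanishes because $\varphi$ is a diffeomorphism over a neighborhood of this annulus. So the normal invariant comes from $\pi_4(G/O)$, whose generator changes the signature by $16$. Both signatures are zero, which proves the claim.

Thus there is a smooth normal bordism from $\varphi$ to the identity, relative to the boundary. Its surgery obstruction lies in $L_5^s(\Z[\Z/4])$, which is zero \cite{Wall}. Surgery in dimension five gives a smooth $s$-cobordism from $V$ to $L\times I$ relative to the boundary. This is a topological product by \cite[Theorem 7.1A]{FQ}. We obtain a homeomorphism $V\to L\times I$ that is the identity near the boundary, and we let $\Sigma$ be the transported smooth structure.

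By construction, $\Sigma$ is concordant to the standard structure. So the two lifts of the stable tangent microbundle to $BO$ are homotopic relative to the boundary. Since $\Top(4)/O(4)\to\Top/O$ is 5-connected, the two lifts to $BO(4)$ are homotopic too. This proves (2).

Finally, (3) follows from Theorem~\ref{thm:CS}. By Cerf's theorem \cite{Cerf} we may adjust the diffeomorphism near the boundary.
\end{proof}

\subsection{The real degree}

Let $W$ be a compact connected oriented manifold of dimension 3 or 4, and let $0\ne\ell\in H^1(W;\Z/2)$. We call $W$ \emph{$\ell$-acyclic} if $H^*(W;\R_\ell)=0$. A \emph{real spin structure} is a spin structure on the double cover together with a lift of the deck involution whose square is $-1$. Composing the lift with the quaternionic structure $j$ gives an antilinear involution on spinors. The Seiberg--Witten map restricts to the configurations fixed by it \cite{Nak,Miy}. The two choices of lift give isomorphic theories.

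Suppose that $W$ is a closed $\ell$-acyclic 4-manifold. Then $W$ and its double cover have equal signatures, so both are zero. The real Bauer--Furuta invariant is therefore a stable map between spheres of the same dimension. We write $d(W)$ for the absolute value of its degree. If $W$ has positive scalar curvature, the only solution is a non-degenerate reducible, and $d(W)=1$.

We use two results.
\begin{itemize}
\item[(R1)] \cite[Theorem 2.12]{Miy}. Let $W=W_0\cup_YW_1$ be closed, where $W_0$, $W_1$ and $Y$ are connected and $\ell$-acyclic. Then the real Bauer--Furuta invariant of $W$ is the Spanier--Whitehead pairing of the relative invariants of $W_0$ and $W_1$. These take values in the real Floer spectra of $Y$ and $-Y$.
\item[(R2)] $d(X_\kappa)=3$.
\end{itemize}
To explain (R2), note that $X_\kappa$ is the result of surgery on the 2-twist spin of $\kappa$. Miyazawa's degree invariant of this 2-knot is $3$ \cite[Section 4]{Miy}. It equals the real degree of the surgered manifold by \cite[Proposition 7.3]{MPT}. There is no ambiguity in (R2): the manifold $X_\kappa$ has only one real spin structure up to the sign of the lift, and it has an orientation-reversing diffeomorphism.

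Now let $Y$ be a 3-torus with $\ell\ne0$ and a real spin structure. The double cover $\widetilde Y$ is a 3-torus, on which the deck involution is a translation. Comparing its spin structure with the translation-invariant one gives a homomorphism
\[
\epsilon\colon H_1(\widetilde Y)=\ker(\ell\colon H_1(Y)\to\Z/2)\longrightarrow\Z/2 .
\]
The condition on the square of the lift says that
\begin{equation}\label{eq:odd}
\epsilon(2a)=1\quad\text{whenever }\ell(a)\neq0 .
\end{equation}

\begin{lem}\label{lem:glue}
Let $W$ be an $\ell$-acyclic 4-manifold with a real spin structure. Suppose that its boundary is a 3-torus on which $\ell\neq0$. Then there is an element $\Psi(W)$ of the stable homotopy ring $\pi_*^s$, defined up to sign, such that
\[
\pm\, d(W_0\cup W_1)=\Psi(W_0)\Psi(W_1)
\]
for every gluing of two such manifolds compatible with the structures. Moreover, $\Psi(T^2\times D^2)=\pm1$.
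\end{lem}

\begin{proof}
Give the boundary $Y$ a flat metric. By \eqref{eq:odd} there are no harmonic spinors on $\widetilde Y$, and by the Weitzenb\"ock formula there are no irreducible critical points. Since $Y$ is $\ell$-acyclic, the origin is the only critical point in the real Coulomb slice, and it is non-degenerate. So all trajectories of finite type are constant. As in the case of positive scalar curvature \cite[Section 10]{Man}, the Conley index of the approximating flow is then that of a hyperbolic fixed point.

Thus the real Floer spectrum of $Y$ is a sphere. We let $\Psi(W)$ be the relative invariant, and the formula follows from (R1). The double of $T^2\times D^2$ has positive scalar curvature, so $\Psi(T^2\times D^2)$ is a unit.
\end{proof}

For $k\geq1$, let $X_k$ be the closed manifold obtained by gluing $k$ copies of $V$ cyclically, using the identity of $L$. Let $X_0=S^1\times L$.

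\begin{prop}\label{prop:degree}
Suppose that $\ell\in H^1(X_k;\Z/2)$ is non-zero on $L$. Then $X_k$ is $\ell$-acyclic, and $d(X_k)=3^k$ for every real spin structure.
\end{prop}

\begin{proof}
The manifold $X_0$ is $\ell$-acyclic and has positive scalar curvature. This settles the case $k=0$.

For $k\ge1$, write $X_k=W\cup_YM'$, so that $X_{k-1}=W\cup_Y(T\times D^2)$. The group $H_1(M')$ is generated by $x$ and $z$. We have $\ell(x)=1$ and $\ell(z)=\ell(\lambda)=0$. So the double cover of $M'$ is $S^1\times E$, as it is for the copy of $M'$ in $X_\kappa$.

The class $x$ acts by $-1$ on $H^0(T_0;\R_\ell)$, and $z$ acts on $H^1(T_0;\R_\ell)$ without eigenvalue $1$. Hence $M'$ is $\ell$-acyclic. By induction and the Mayer--Vietoris sequence, so are $W$ and $X_k$.

A spin structure on $S^1\times E$ is determined by its restriction to the boundary. Since $\lambda$ bounds a fibre $T_0$, we always have $\epsilon(\lambda)=1$. In view of \eqref{eq:odd}, a real spin structure on $M'$ is determined, up to the sign of the lift, by $\epsilon(z)$. We compute this value in two ways.

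In $X_\kappa$, the class $z\pm\lambda$ bounds a meridian disk of $T^2\times D^2$. So $\epsilon(z\pm\lambda)=1$, and $\epsilon(z)=0$. By (R2) and Lemma~\ref{lem:glue}, this structure has $\Psi(M')=\pm3$.

In $X_k$, the class $z+2x$ bounds a meridian disk of a Heegaard solid torus. Near this disk, $W$ is the product of the solid torus with an interval, so the translation-invariant normal framing extends over the disk. Thus $\epsilon(z+2x)=1$. By \eqref{eq:odd} we again get $\epsilon(z)=0$, so $\Psi(M')=\pm3$ here too.

Finally, since $\epsilon(\lambda)=1$, the real spin structure on $W$ extends over $T\times D^2$. By Lemma~\ref{lem:glue} and induction, $\Psi(W)=\pm3^{k-1}$. Hence $d(X_k)=3^k$.
\end{proof}

\subsection{Families and actions of order four}

Let $G=\mathrm{Pin}(2)=S^1\cup jS^1$. Consider a smooth bundle over a compact base $B$, with fibre $S^1\times S^3$ and a fibrewise spin structure. Choose a fibrewise metric. Restrict the Seiberg--Witten map to pairs of a coexact 1-form and a spinor; that is, take its fibre over the spin connection in the Picard torus.

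Since $b^+=0$, the operator $d^+$ is an isomorphism on coexact forms. Finite-dimensional approximation \cite{BF,Szy,BK} therefore gives a fibrewise $G$-map
\begin{equation}\label{eq:model}
\mu\colon(U\oplus W_0)^+\longrightarrow(U\oplus W_1)^+,\qquad \mu|_{U}=\id .
\end{equation}
Here $U$ is a real vector bundle on which $S^1$ acts trivially and $j$ acts by $-1$. The bundles $W_0$ and $W_1$ are quaternionic and have the same rank. The map $\mu$ is an invariant of the spin bundle, up to suspension by bundles of these two types and homotopy through maps of this form.

For $B=S^1$ we extract a number from $\mu$, in the spirit of \cite{LM}. Choose a quaternionic isomorphism $A\colon W_0\to W_1$. Using a cut-off function, homotope $\mu$ so that it equals $\id\oplus A$ near the zero section. The remaining zeros form a compact subset of the complement of $U$, where $G$ acts freely. So we can make $\mu$ transverse to zero there. These zeros then form finitely many $G$-orbits, and we let $n\in\Z/2$ be their number.

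The group $GL_r(\mathbb H)$ is connected and simply connected, so $A$ is unique up to homotopy. The same construction over $S^1\times I$ shows that $n$ is an invariant of the spin bundle.

\begin{lem}\label{lem:zero}
If a diffeomorphism of $S^1\times S^3$ is isotopic to the identity, then $n=0$ for its mapping torus, with any fibrewise spin structure.
\end{lem}

\begin{proof}
The spin bundle is the mapping torus of one of the two lifts $\pm1$ of the identity. These act on configurations as the central elements $\pm1\in G$. Take the map \eqref{eq:model} for a single fibre, and perturb it as above. The zeros away from the origin are isolated and carry a free circle action, so there are none. The mapping torus of this map represents the family, and it has no zeros away from the zero section.
\end{proof}

Now let $C=\langle c\rangle\cong\Z/4$ act freely on $X\cong S^1\times S^3$, and trivially on its real cohomology. Fix a spin structure on $X/C$, and pull it back to $X$. Then $C$ acts on spinors, commuting with $G$. With an invariant metric, we can take the map \eqref{eq:model} for $X$ to be $G\times C$-equivariant.

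The $C$-equivariant index of the Dirac operator is zero, since the action is free and the signature vanishes. So we may identify $W_0$ with $W_1$ equivariantly. Then $\mu$ is a self-map of $\mathcal E^+$, where $\mathcal E=U\oplus W_0$.

Let $H\subset G\times C$ be the cyclic group of order four generated by $(j,c)$. Its square $(-1,c^2)$ fixes the configurations on $X/\langle c^2\rangle$, for the spin structure obtained by dividing by $-c^2$. In this spin structure, $c$ gives a lift of the deck involution over $X/C$ with square $-1$. So the $H$-fixed configurations are the real configurations for a real spin structure on $X/C$. Here $\ell$ is the non-trivial homomorphism $C\to\Z/2$. No harmonic 1-form is lost, since $(j,c)$ acts on them by $-1$. Therefore
\begin{equation}\label{eq:fixed}
|\deg\mu^H|=d(X/C).
\end{equation}

The next result is an analogue for order four of the formula for involutions in \cite{KPT}.

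\begin{prop}\label{prop:isotopy}
If $d(X/C)\equiv\pm3\pmod 8$, then $c$ is not isotopic to the identity.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:zero}, it suffices to show that $n=1$ for the mapping torus of $c$. This family is represented by the mapping torus of $\mu$. We may assume that $\mu$ is the identity near $0$, and smooth near its zeros. The perturbations in the first three steps are $G\times C$-equivariant, small, and compactly supported in $\mathcal E\setminus U$.

The isotropy group of a point of $\mathcal E\setminus U$ meets $G$ trivially. Suppose that it contains an element $(j',c^k)$ with $j'\in jS^1$. Since $j'^2=-1$, the exponent $k$ must be odd, and the group is conjugate to $H$. All other isotropy groups lie in $S^1\times C$. The normalizer of $H$ is $\langle j\rangle\times C$. So the Weyl group of $H$ is $\langle j\rangle\cong\Z/4$, and it acts freely on $\mathcal E^H\setminus U$.

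\emph{Step 1.} Perturb $\mu$ so that $\mu^H$ is transverse to zero. Its zeros are the origin and some number $r$ of free $\langle j\rangle$-orbits. The local degree is $1$ at the origin, and is constant on each orbit. So $\deg\mu^H=1+4q$ with $q\equiv r\pmod 2$. By \eqref{eq:fixed} and the hypothesis, $r$ is odd.

\emph{Step 2.} Let $p\neq0$ be a zero of $\mu^H$. The tangent line to its $G\times C$-orbit is the sign representation $\R_-$ of $H$. Let $S$ be the orthogonal complement of this line, so that $\mathcal E\cong S\oplus\R_-$ as representations of $H$. The derivative $d\mu_p\colon S\to\mathcal E$ is an isomorphism on $H$-fixed parts.

Injective $H$-maps $S\to S\oplus\R_-$ are dense among all $H$-maps. So we can make this derivative injective by a perturbation that does not change $\mu^H$. Each of the $r$ orbits is now an isolated, cleanly cut out component of the zero set, with cokernel $\R_-$.

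\emph{Step 3.} The remaining non-zero zeros form a compact set, whose isotropy groups lie in $S^1\times C$. Let $H'$ be maximal among these groups. The Weyl group of $H'$ acts freely near the zeros in question in $\mathcal E^{H'}$. So we can make $\mu^{H'}$ transverse there. Those zeros are then isolated in $\mathcal E^{H'}$ and carry a free action of $S^1$, so there are none. By descending induction on the isotropy type, we remove all the remaining zeros.

\emph{Step 4.} The group $G$ acts simply transitively on each of the $r$ orbits. In the mapping torus, each orbit gives a clean component of the zero set whose quotient by $G$ is a circle. Going once around this circle applies $c$, and we return to $p$ by applying $j$. So the holonomy of the cokernel line bundle is the action of $(j,c)$ on $\R_-$, and the bundle is the M\"obius bundle.

A small generic $G$-equivariant perturbation replaces the circle by the zeros of a generic section of this bundle. Their number is odd. Thus $n\equiv r\equiv1\pmod 2$.
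\end{proof}

Over higher-dimensional bases we can recover the whole degree. Put $B_k=S^{2k+1}/C$.

\begin{prop}\label{prop:borel}
Let $X$ and $X'$ be two $C$-manifolds as above. Suppose that, for every $k$, the bundles $S^{2k+1}\times_CX$ and $S^{2k+1}\times_CX'$ over $B_k$ are isomorphic as smooth spin bundles. Then $d(X/C)=d(X'/C)$.
\end{prop}

\begin{proof}
For a family over $B$, suspend \eqref{eq:model} by another copy of $U$, and restrict to $J=\langle j\rangle$. We regard $U\oplus U$ as $U\otimes\C$, and we use $j$ as the complex structure on $W_0$ and $W_1$. Then both sides are complex $J$-bundles. The Thom class of the target pulls back to $\alpha$ times the Thom class of the source, for a unique
\[
\alpha\in K_J(B)=R(J)\otimes K(B).
\]
This element is an invariant of the spin bundle.

For $S^{2k+1}\times_CX$, the element $\alpha$ is the image of the equivariant $K$-theory degree $\alpha_X\in R(J)\otimes R(C)$ of $\mu$. The source and target of $\mu$ are isomorphic representations. So the character formula \cite[Section 9.7]{tD} shows that the trace of $\alpha_X$ at $(j,c)$ is $\deg\mu^H$.

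Since $C$ is a 2-group, $R(C)\to\varprojlim K(B_k)$ is injective \cite{At}. Hence $\alpha_X=\alpha_{X'}$, and the result follows from \eqref{eq:fixed}.
\end{proof}

\subsection{Proof of the main results}

Let $N=S^3\times I$, and let $c$ act on $N$ by left multiplication by $i$. Proposition~\ref{prop:formal} gives a $c$-invariant smooth structure $\widetilde\Sigma$ on $N$. It also gives a path $\omega$ in $\Smf(N)$ from the formal structure of $\widetilde\Sigma$ to the standard structure $\tau$. Each $\omega(s)$ is lifted from $L\times I$, and so is fixed by $c$. Both $\widetilde\Sigma$ and $\omega$ are standard on a collar of $\del N$.

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Choose a smooth function $\theta\colon I\to[0,1]$ that is $0$ near $\del I$ and $1$ outside a smaller collar. Define
\[
k_u(v,t)=(e^{u\theta(t)\pi i/2}v,\,t),\qquad u\in[0,1].
\]
The map $k_1$ equals $c$ outside the collar, and it is smooth for the standard structure. So it is a diffeomorphism of $N_{\widetilde\Sigma}$, and it fixes every $\omega(s)$.

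It follows that $u\mapsto k_u^*\omega(s)$ is a loop for each $s$. For $s=0$ this is the loop associated with the topological isotopy $k_u$ of $N_{\widetilde\Sigma}$. For $s=1$ it is constant, because each $k_u$ is smooth for the standard structure. Hence $k_1$ is a formally trivial diffeomorphism of $N_{\widetilde\Sigma}$.

Glue the two ends of $N_{\widetilde\Sigma}$ to obtain $X\cong S^1\times S^3$. The group $C$ acts freely on $X$ with quotient $X_1$, which is spin because it is homeomorphic to $S^1\times L$. Deforming $\theta$ to the constant function $1$ changes $k_1$ only where the smooth structure is standard. So $k_1$ is smoothly isotopic to $c$ on $X$. By Propositions~\ref{prop:degree} and~\ref{prop:isotopy}, it is not smoothly isotopic to the identity of $X$.

By Proposition~\ref{prop:formal}(3), we may identify $N_{\widetilde\Sigma}$ with the complement of a smaller open disk in $D^4$. Let $f\in\Diff_\del(D^4)$ be the extension of $k_1$ by the identity. Then $f$ is formally trivial.

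Let $f'$ be a copy of $f$ supported in a small disk inside $N_{\widetilde\Sigma}$. Then $f'$ and $k_1$ become isotopic in $D^4$. By isotopy extension, the kernel of
\[
\pi_0\Diff_\del(N_{\widetilde\Sigma})\longrightarrow\pi_0\Diff_\del(D^4)
\]
is generated by the Dehn twist along $S^3$, which has order at most two. On $X$ this twist interchanges the two spin structures, whereas $f'$ and $c$ preserve them. So $f'$ is isotopic to $k_1$. Thus $f$ is non-trivial in $S^1\times S^3$, and hence in $D^4$. It is non-trivial in $S^4$ because $\Diff(S^4)\simeq O(5)\times\Diff_\del(D^4)$.
\end{proof}

The corollary follows by placing $f$ in a disk in the given manifold.

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Let $\cF(X)$ be the homotopy fibre of $\Sm(X)\to\Smf(X)$ over $\tau$. We must show that $\cF(D^4)$ has infinitely many non-zero homotopy groups.

\emph{Step 1.} View $N$ as the complement of a smaller open disk $D'\subset D^4$. The spaces of smooth and of topological embeddings of $D'$ in the interior of $D^4$ are equivalent to $O(4)$ and $\Top(4)$. So isotopy extension gives a fibre sequence
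\[
\Sm(N)\longrightarrow\Sm(D^4)\longrightarrow\Top(4)/O(4).
\]
It maps to the fibre sequence $\Smf(N)\to\Smf(D^4)\to\Top(4)/O(4)$ given by restriction to $D'$, and the map of bases is an equivalence. Hence $\cF(N)\simeq\cF(D^4)$. The first sequence also shows that $\Sm(N)$ is connected.

From now on, write $\cF=\cF(N)$. Allowing intervals of variable length, stacking makes $\cF$ a monoid. The group $C$ acts on it by monoid automorphisms. The pair $v=(\widetilde\Sigma,\omega)$ is a $C$-fixed point of $\cF$. Let $\cF_0$ be the component of the unit.

\emph{Step 2.} We find a $C$-fixed point $w\in\cF_0$ with the same underlying smooth structure as $v^4$. Since $\Sm(N)$ is connected, the homomorphism $\pi_1\Smf(N)\to\pi_0\cF$ is onto. Let $\phi$ map to the class of $v$.

Since $N/\del N\simeq S^1\vee S^4$ and $\Top(4)/O(4)$ is 2-connected, we have $\pi_1\Smf(N)=\pi_5(\Top(4)/O(4))$. So $\phi$ is represented by a loop supported in a small disk. Place its inverse in a small disk of $L\times I$. The lift to $N$ is a $C$-fixed loop representing $-4\phi$. Appending this loop to the path in $v^4$ gives $w$.

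\emph{Step 3.} Suppose that $\pi_j\cF_0=0$ for all $j>e$. Consider the Postnikov tower $P_j$ of $\cF_0$, and write $(-)^{hC}$ for homotopy fixed points. Each $\pi_0(P_j^{hC})$ is a group under stacking. The kernel of $\pi_0(P_j^{hC})\to\pi_0(P_{j-1}^{hC})$ is a quotient of $H^j(C;\pi_j\cF_0)$, which is annihilated by $4$ for $j\geq1$. Hence $w^{4^e}$ is trivial in $\pi_0(\cF_0^{hC})$.

Put $q=4^{e+1}$. Then the smooth structure underlying $v^q$ and the standard structure lie in the same component of $\Sm(N)^{hC}$.

\emph{Step 4.} A point of $\Sm(N)^{hC}$ is a fibrewise smooth structure on the topological bundle $EC\times_CN\to BC$ that is standard near the boundary. So the two structures of Step 3 are joined by a path of fibrewise smooth structures.

Glue the two ends of $N$, and restrict to $B_k$. We obtain an isomorphism between the Borel bundles of the $C$-covers of $X_q$ and $X_0$. Fix a spin structure on the topological manifold $S^1\times L$. It determines a fibrewise spin structure along the whole path, so this is an isomorphism of smooth spin bundles.

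Proposition~\ref{prop:borel} now gives $d(X_q)=d(X_0)$. By Proposition~\ref{prop:degree}, this says that $3^q=1$, which is a contradiction.
\end{proof}

\end{document}
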